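# Extremal black holes at the threshold of gravitational collapse of charged scalar fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the boundary between dispersion and black hole formation for a massless charged scalar field in spherical symmetry. For any mass $M$ and fundamental charge $q$ with $|q|M$ large enough, we construct a smooth one-parameter family of $C^\infty$ asymptotically flat initial data on $\mathbb R^3$. The family starts at flat space, and its compactness $2m/r$ can be made as small as we wish. Below a critical value of the parameter, every member disperses and is future causally geodesically complete. Above it, every member forms a sub-extremal Reissner–Nordström black hole. The critical member forms an exactly extremal black hole of mass $M$ in finite advanced time. This proves the conjecture of Kehle and Unger that extremal critical collapse occurs for the charged scalar field. The argument is entirely analytic.

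## I. Introduction

A concentration of self-gravitating matter may disperse or form a black hole, and the solutions that separate these outcomes are a natural place to test cosmic censorship. For a massless scalar field, Choptuik found numerically that the black hole mass goes to zero at the threshold [1]. In the corresponding regime for a charged field, the charge goes to zero faster than the mass [2]. Charged matter also allows a different possibility. The Reissner–Nordström (RN) solution has a horizon only for $|Q|\le M$, so the last black hole in a family might be an extremal one of finite size.

Torres and Alcubierre [3] evolved shells of charged scalar field, some with $|Q|>M$, and obtained black holes with $|Q|/M$ no larger than about $0.6$. Recent simulations reach $0.993$ [4]. Kehle and Unger [5] proved by characteristic gluing that $|Q|=M$ can be attained, with any finite degree of differentiability, when $|q|M$ is large. After the work in [6, 7], Lee [8] showed that this gluing is possible precisely when $|q|M>1/2$. These theorems produce individual extremal black holes. They do not say whether nearby solutions disperse, and the construction of $C^\infty$ examples was left open in [5].

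Kehle and Unger later proved that extremal black holes lie on the threshold of collapse for charged Vlasov matter [9]. They called this *extremal critical collapse* and conjectured that it also occurs for the charged scalar field. An extremal threshold has since been established for a neutral scalar field near RN [10], and found numerically for a charged field scattering off a super-extremal background [11]. Neither setting has a regular center. With a regular center, Ref. [12] reports that the phenomenon had been neither proved nor seen numerically.

Here we prove the conjecture, with $C^\infty$ solutions. From [9] and Ori's bouncing dust [13] we take the idea of letting the matter bounce at a radius smaller than $M$, and of building the spacetime starting from the bounce. The new difficulty is that a wave, unlike the Vlasov beams of [9], scatters towards the center, where it could form a small black hole. We therefore prescribe the field just after the bounce, as an outgoing high-frequency beam, and show that its backscatter is smaller than any power of $1/q$. We then recover the bounce by evolving to the past, using an exact nonlinear identity.

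Section II gives the field equations, and Section III the data from which the construction starts. Section IV develops the analysis tools. The theorem is stated and proved in Section V, and its scope is discussed in Section VI.

## II. Field equations

### A. Einstein–Maxwell–Klein–Gordon system in spherical symmetry

We use the conventions of [5], in which the scalar field $\varphi$ is $\sqrt{4\pi}$ times that of [3] and $D_\mu=\partial_\mu+iqA_\mu$. Complex conjugation allows us to take $q>0$. The metric is
$$ds^2=-\Omega^2du\,dv+r^2d\omega^2 ,$$
and we set $\lambda=\partial_vr$, $\nu=\partial_ur$ and, where $\lambda\ne0$, $\kappa=\Omega^2/4\lambda$. If $Q$ is the enclosed charge, the Einstein equations are
$$\partial_u(r\lambda)=\partial_v(r\nu)=-\kappa\lambda\left(1-\frac{Q^2}{r^2}\right),\tag{1}$$
$$\partial_u\partial_v\ln(r\Omega^2)=\frac{\kappa\lambda}{r^2}\left(1-\frac{3Q^2}{r^2}\right)-2\,{\rm Re}\big[D_u\varphi\,(D_v\varphi)^*\big],\tag{2}$$
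$$\partial_u\frac{\nu}{\Omega^2}=-\frac{r|D_u\varphi|^2}{\Omega^2},\qquad \partial_v\frac{\lambda}{\Omega^2}=-\frac{r|D_v\varphi|^2}{\Omega^2}.\tag{3}$$

### B. Mass function

The Hawking mass $m$ is defined by $1-2m/r=-4\lambda\nu/\Omega^2=-\nu/\kappa$. We also write
$$\varpi=m+\frac{Q^2}{2r},\qquad B=\frac{Q^2}{r^3}-\frac{2m}{r^2}.$$
In an RN region $\varpi$ is the mass parameter. Equations (1) and (3) give
$$\partial_u\ln\lambda=\kappa B,\qquad \partial_v\ln\kappa=\frac{r|D_v\varphi|^2}{\lambda},\tag{4}$$
$$2\partial_vm=(r-2m)\,\partial_v\ln\kappa+\frac{\lambda Q^2}{r^2},\qquad 2\partial_um=-\frac{r^2|D_u\varphi|^2}{\kappa}+\frac{\nu Q^2}{r^2}.\tag{5}$$

### C. Electromagnetic and scalar fields

In the gauge $A=-k\,du$, and with $\psi=r\varphi$, the matter equations are
$$\partial_uQ=-q\,{\rm Im}\big[\psi(D_u\psi)^*\big],\qquad \partial_vQ=q\,{\rm Im}\big[\psi\,\partial_v\psi^*\big],\qquad \partial_vk=\frac{2\kappa\lambda Q}{r^2},\tag{6}$$
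$$(\partial_u-iqk)\,\partial_v\psi=\kappa\lambda\left(\frac Br+\frac{iqQ}{r^2}\right)\psi .\tag{7}$$

## III. Initial data

We begin with data on two null cones. The Cauchy data will be read off from the resulting spacetime.

Fix $\eta\in(0,1)$ and put $R=200/\eta$. We choose small constants $\delta$, $k_0$, $w$ in this order, and finally take $q$ large. We write $\ell=qw$ and $x=u/w$. The parameter of the family is an amplitude $p\in[0,2]$, and all estimates are uniform in $p$.

### A. A charged beam

Let $b_0(x)$ be proportional to $\exp\{-[x(\tfrac12-x)]^{-3}\}$ on $(0,\tfrac12)$ and zero elsewhere, normalized by $\int b_0^2\,dx=2$. It is of Gevrey class $4/3$, meaning that $|\partial_x^jb_0|\le C^{j+1}(j!)^{4/3}$.

On the ingoing cone $v=0$, $u\le w$, we prescribe
$$r=1+w-u,\qquad k=k_0,\qquad \psi=\frac{p\,b_0(x)}{q\sqrt{wk_0}} .$$
On its innermost sphere $S=(w,0)$ we set
$$Q=0,\qquad m=p^2q^{-4}.\tag{8}$$
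This small mass will let us attach a smooth center. The constraints (5) and (6) give
$$Q=p^2\int_x^1b_0^2\,dx',\qquad 2\partial_xm=-\Big(1-\frac{2m}r\Big)p^2f_0-\frac{wQ^2}{r^2},\tag{9}$$
where $p^2f_0=wr^2|D_u\varphi|^2$, that is,
$$f_0=k_0b_0^2+\frac1{k_0}\Big(\frac{b_0'}{\ell}+\frac{b_0}{qr}\Big)^2 .$$
For $w\le k_0$ and $q$ large we have $f_0=O(k_0)$. The equation for $m/p^2$ is linear. It shows that on $0\le x\le1$ we have $m\ge0$, and that $m/p^2$ and its derivative with respect to $p^2$ are $O(k_0)$. In particular $2m/r\le1/2$ there.

On the outgoing cone $u=0$, $v\ge0$, we prescribe $\psi=0$ and $r=\bar r(v):=1+w+v$.

### B. Total mass and charge

The region $u\le0$, $v\ge0$ is RN, with
$$Q_p=2p^2,\qquad M_p=m(0,0)+\frac{2p^4}{1+w}\le33 .$$
Therefore
$$\frac{M_p}{Q_p}=\frac{p^2}{1+w}+O(k_0)\tag{10}$$
in $C^1$ as a function of $p^2$. This ratio is strictly increasing, and it crosses $1$ transversally at a single value $p_*=1+O(k_0)$. The critical mass is close to $2$, whereas the beam starts at $r\approx1$.

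The spacetime will consist of four regions.

| Region | Range | Treated in |
|---|---|---|
| Exterior | $u\le0,\ v\ge0$ | exactly RN |
| Beam | $0\le u\le w,\ v\ge0$ | Section V A |
| Interior | $u\ge w$ | Section V B |
| Bounce | $w-R\le u\le w$, small $v\le0$ | Section V C |

## IV. Analysis tools

### A. Local theory

We use the standard local theory of the Cauchy and characteristic problems: existence, uniqueness, and stability and smooth dependence on compact sets. We need two further facts.

*Matching.* Derivatives transverse to a null cone obey transport equations along it (see [5]). Hence two smooth solutions with the same data on a cone join smoothly across it if they agree to all orders at one of its spheres.

*Extension principle* (Kommemi [14]). A smooth solution on a characteristic rectangle with its future vertex removed extends smoothly to that vertex, provided that $r$ is bounded above and away from zero and $\iint\Omega^2du\,dv<\infty$.

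### B. Gevrey norms

We use Gevrey norms with a variable radius, a classical device for Goursat problems. For $0\le x\le1$, $v\ge0$ and constants $L,\mu\ge1$, let $\langle v\rangle=1+v$ and
$$\Lambda=Le^{\mu x+v/\langle v\rangle},\qquad W_j=\frac{(j!)^{4/3}\Lambda^j}{(j+1)^2},\qquad \|g\|_s=\sup_{j,x,v}\frac{|\partial_x^jg|}{(j+1)^sW_j}.$$
The Leibniz rule and the inequality
$$\sum_{n=0}^j(n+1)^{-2}(j-n+1)^{-2}\le14\,(j+1)^{-2}\tag{11}$$
give $\|g_1g_2\|_{s+t}\le14\|g_1\|_s\|g_2\|_t$ for $s,t\ge0$. In particular, power series can be applied to functions with small $\|\cdot\|_0$. Directly from the definition,
$$\Big\|\int_0^xg\,dx'\Big\|_0\le4\|g\|_0,\qquad \|\partial_xg\|_{4/3}\le Le^{\mu+1}\|g\|_0 .\tag{12}$$
Since $\partial_vW_j=jW_j/\langle v\rangle^2$, we also have
$$\Big|\partial_x^j\int_0^vg\,dv'\Big|\le2(j+1)^{s-1}W_j\,\|\langle v\rangle^2g\|_s .\tag{13}$$
We call a function *flat* if it vanishes to infinite order at $x=0$.

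**Lemma 1.** *Let $C_1\ge1$ and $\mu\ge28C_1^2$. Suppose that $0<k\le C_1$ and*
$$|\partial_x^n(1/k)|\le C_1(n!)^{4/3}(n+1)^{-2}\Lambda^{n-1}\qquad(n\ge1).\tag{14}$$
*If $g$ is flat and $k^{-1}\partial_xy-i\ell y=g$ with $y|_{x=0}=0$, then $\|y\|_{1/3}\le2C_1\|g\|_{4/3}$, for every real $\ell$.*

*Proof.* The function $y$ is flat. Differentiate the equation $j$ times. The term containing $\ell$ only rotates the phase of $\partial_x^jy$, so
$$|\partial_x^jy|\le C_1\int_0^x\Big[|\partial_x^jg|+\sum_{n=1}^j\binom jn|\partial_x^n(1/k)|\,|\partial_x^{j+1-n}y|\Big]dx'.\tag{15}$$
Fix $v$, and let $Y$ be the norm $\|y\|_{1/3}$ restricted to this $v$ and to $j\le j_{\max}$. For $1\le n\le j$ we have $\binom jn\ge j+1-n$, and hence
$$\binom jn\big[n!\,(j+1-n)!\big]^{4/3}=(j!)^{4/3}\binom jn^{-1/3}(j+1-n)^{4/3}\le j\,(j!)^{4/3}.$$
By (11), the sum in (15) is at most $14C_1Yj(j+1)^{1/3}W_j$. For $j\ge1$ we have $\int_0^xW_j\,dx'\le W_j/\mu j$, and for $j=0$ the sum is empty. Thus $Y\le C_1\|g\|_{4/3}+Y/2$. Now let $j_{\max}\to\infty$. ∎

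By Gronwall's inequality, (15) also gives a finite-order version: bounds on the first $j$ derivatives of $1/k$ and $g$ imply bounds on those of $y$, independent of $\ell$.

### C. Weak fields with a regular center

Small-data global existence is due to Christodoulou [15] for a neutral field and to Chae [16] for a charged one. We follow their method, because we need the dependence on $q$.

Use coordinates $(u,r)$, with $\kappa=1$ and $k=0$ on the axis. In this subsection $u=0$ is the initial cone. Let $h=\partial_r\psi$, so that $\varphi=r^{-1}\int_0^rh\,dr'$ and $r\varphi_r=h-\varphi$. The equations become
$$\frac{\kappa_r}{\kappa}=r|\varphi_r|^2,\qquad Q_r=qr\,{\rm Im}(\varphi h^*),\qquad k_r=\frac{2\kappa Q}{r^2},\qquad (r\nu)_r=-\xi,$$
where $\xi=\kappa(1-Q^2/r^2)$, together with
$$(\partial_u+\nu\partial_r-iqk)h=\nu_r(\varphi-h)+iq\kappa Q\varphi/r .\tag{16}$$
Write $T=1+u$ and $Z=1+u+r$.

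**Lemma 2.** *There is an absolute constant $c_0>0$ with the following property. Let $q\ge1$. Take smooth data on an outgoing cone which, near the vertex, are induced by a smooth solution. If*
$$d:=\sup_r\,(1+r)^2(|h|+|h_r|)\le c_0/q,$$
*then the solution is smooth for all $u,r\ge0$, and with absolute constants*
$$|\varphi|\le\frac{Cd}{TZ},\qquad |Q|\le\frac{Cqd^2}{T^2},\qquad 0\le m\le\frac{Cd^2}{T^3},\tag{17}$$
$$|\kappa-1|+|\nu+1|+|\nu_r|+(1+r)\kappa_r\le Cd^2/T^2 .\tag{18}$$

*Proof.* We work in the triangle cut off by an arbitrary ingoing ray, and assume $|h|+|h_r|\le8d/Z^2$. Using $\varphi_r=r^{-2}\int_0^rr'h_r\,dr'$ for $r\le1$ and $r\varphi_r=h-\varphi$ for $r\ge1$, we find
$$|\varphi|+(1+r)|\varphi_r|\le\frac{Cd}{TZ},\qquad |Q_r|\le\frac{Cqd^2r}{TZ^3},\qquad |Q|\le\frac{Cqd^2r^2}{T^2Z^2}.$$
Next, $\nu_r=-r^{-2}\int_0^rr'\xi_r\,dr'$ and $r\nu_{rr}=-\xi_r-2\nu_r$. As $qd\le c_0$, it follows that
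$$\kappa_r+|\xi_r|\le\frac{Cd^2}{(1+r)T^2Z^2},\qquad |\nu_r|+r|\nu_{rr}|\le\frac{Cd^2}{(1+r)T^3Z}.$$
These bounds and (5) imply (17) and (18).

Differentiating (16) gives the same transport operator acting on $h_r$, with source
$$\nu_r(\varphi_r-2h_r)-r\nu_{rr}\varphi_r+iqk_rh+iq\,(\kappa Q\varphi/r)_r .$$
Every term here, and every term on the right of (16), is at most $Cq^2d^3T^{-2}Z^{-2}$. Since $\nu\le-1/2$, the weight $Z$ stays above half of its final value along a backward characteristic. Integration gives
$$Z^2(|h|+|h_r|)\le4d+Cq^2d^3,$$
which improves the assumption when $c_0$ is small.

For $n\ge2$, the transport equation for $\partial_r^nh$ has a source bounded by $C(1+\|h\|_{C^n})$, with $C$ depending on $q$, the triangle and $\|h\|_{C^{n-1}}$. Indeed, $\varphi$, $Q/r^2$ and $\nu_r$ are weighted radial averages of $h$, $q\,{\rm Im}(\varphi h^*)$ and $-\xi_r$. The only apparent extra derivative occurs as $r\partial_r^{n+1}\varphi=\partial_r^nh-(n+1)\partial_r^n\varphi$. By Gronwall's inequality and (16), all $(u,r)$ derivatives stay bounded up to any finite time $u_*$.

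To continue past $u_*$, use null coordinates $t\mp\varrho$, with $t$ the proper time on the axis, and the gauge $A_\varrho=0$. This change is smooth up to $\varrho=0$. Smoothness in four dimensions amounts to the absence of a conical defect and the vanishing on the axis of the odd $\varrho$-derivatives of $\Omega^2$, $r/\varrho$, $\varphi$ and $A_t$. These conditions hold for $u<u_*$, and by continuity they and their $t$-derivatives hold at the vertex of $u=u_*$. The slice of constant $t$ through that vertex therefore carries smooth Cauchy data. The Cauchy problem continues the solution near the axis, and the characteristic problem continues it elsewhere. ∎

## V. Results

**Theorem.** *For every $\eta\in(0,1)$ there is $N$ such that the following holds whenever $|q|M\ge N$. There is a family $\Psi_p$, $0\le p\le2$, of spherically symmetric $C^\infty$ Cauchy data on $\mathbb R^3$, depending smoothly on $p$, and a value $p_*\in(0,2)$, with these properties.*

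1. *$\Psi_0$ is a slice of Minkowski space. Each $\Psi_p$ satisfies $0\le2m/r\le\eta$, and outside a compact set it is a static slice of RN.*
2. *For $p<p_*$, the future development is future causally geodesically complete and has no black hole. It disperses at the rates (17) and (18).*
3. *For $p=p_*$, the future development has a complete null infinity and a black hole, but no trapped spheres of symmetry. After a finite advanced time its exterior, including the event horizon, is exactly extremal RN of mass $M$.*
4. *For $p>p_*$, the future development has a complete null infinity and contains trapped spheres. After a finite advanced time its exterior is exactly sub-extremal RN. The final ratio $Q/M$ tends to $1$ as $p\downarrow p_*$.*

We work with the data of Section III and rescale at the end.

### A. Evolution of the beam

We will show that, for $q$ large, the solution exists on $0\le x\le1$, $v\ge0$, with $m$, $Q$, $\ln\kappa$ bounded and $\lambda$, $r/\bar r$ close to $1$. We will also show that
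$$\psi/p,\quad\langle v\rangle^2\partial_v\psi/p\quad\text{are } O(q^{-\infty})\text{ on } x\ge\tfrac12 ,\tag{19}$$
together with all their derivatives. Here $O(q^{-\infty})$ means $O(q^{-n})$ for every $n$, uniformly in $v$.

**Reduced system.** We factor out the amplitude predicted by geometric optics:
$$\psi=\frac{p\,b}{q\sqrt{wk}},\qquad y=\frac{\partial_vb}{\sqrt k},\qquad \beta=\frac{\kappa\lambda Q}{r^2k^{3/2}},\qquad r=\bar r(1+\rho).$$
Then $\partial_v\psi=p(y-\beta b)/(q\sqrt w)$. The two terms of (7) proportional to $qQb$ cancel, leaving
$$(\partial_x-i\ell k)y=f:=\partial_x(\beta b)+\frac{w\kappa\lambda Bb}{r\sqrt k},\qquad y|_{x=0}=0 .\tag{20}$$
We take $X=(b,Q,\varpi,\ln\kappa,\rho)$ as the unknown. It determines first
$$\ln\lambda=w\int_0^x\kappa B\,dx',\qquad k=k_0+\int_0^v\frac{2\kappa\lambda Q}{r^2}\,dv',\tag{21}$$
and then $y$ through (20). The remaining equations are
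$$\partial_vb=\sqrt k\,y,\qquad \partial_vQ=\frac{p^2\,{\rm Im}(by^*)}{\ell\sqrt k},\qquad \partial_v\ln\kappa=\frac{p^2}{q\ell\,r\lambda}\Big|y-\beta b-\frac{\lambda b}{r\sqrt k}\Big|^2,\tag{22}$$
$$\partial_v\varpi=\frac{r-2m}{2}\,\partial_v\ln\kappa+\frac{Q\,\partial_vQ}{r},\qquad \bar r\rho=-wx+\int_0^v(\lambda-1)\,dv' .\tag{23}$$
Substituting (22) into (23) and integrating from the data at $v=0$ defines a map $X\mapsto\mathcal T X$.

**An invariant set.** Let $X_0=(b_0,Q_0,\varpi_0,\ln\kappa_0,0)$, where in this subsection the subscript denotes the value at $v=0$. Put
$$\hat k=k_0+2\kappa_0Q_0\int_0^v\bar r^{-2}dv'\ \ge\ k_0 .$$
Gevrey classes are closed under products, primitives and composition with analytic functions [17]. By (9) and $\kappa_0=(1-2m_0/r)^{-1}$, we can therefore choose $L$ so that $X_0$, $\kappa_0$, $\hat k^{\pm1/2}$ and $1/\hat k$ all satisfy
$$|\partial_x^jg|\le C(j!)^{4/3}(j+1)^{-2}L^j .$$
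Here $L$ and $C$ depend only on $k_0$. Below, dependence on $\mu$ is shown explicitly.

Let $\mathcal K$ be the set of continuous $X$ with $b$ flat and $\|X-X_0\|_0\le\varepsilon$. For small $\varepsilon$ and $w\le\varepsilon$, equations (12), (13) and (21) give, on $\mathcal K$,
$$\|\lambda-1\|_0\le Cw,\qquad \|k-\hat k\|_0+\|1/k-1/\hat k\|_0\le C\varepsilon,\qquad \|\langle v\rangle^2f/k\|_{4/3}\le C_\mu .$$
If $\varepsilon\le e^{-\mu-1}$, then (14) holds with a constant $C_1$ independent of $\mu$. We fix $\mu=28C_1^2$, then $\varepsilon$, and then $w$ so small that the new $\rho$ in (23) has norm at most $\varepsilon$.

Lemma 1 gives $\|\langle v\rangle^2y\|_{1/3}\le C_\mu$. The expressions for $\partial_vQ$, $\partial_v\ln\kappa$ and $\partial_v\varpi$, multiplied by $\langle v\rangle^2$, are then bounded by $C_\mu/\ell$ in $\|\cdot\|_{2/3}$. By (13), the corresponding components of $\mathcal TX-X_0$ are $O(1/\ell)$ in $\|\cdot\|_0$.

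For the component $b$, write (20) as
$$y=\frac{\partial_xy-f}{i\ell k}.\tag{24}$$
This gives $|\partial_x^jy|\le C_{\mu,j}\,\ell^{-1}\langle v\rangle^{-2}$ for each $j$. Combining it with (13), we obtain
$$\frac1{W_j}\Big|\partial_x^j\int_0^v\sqrt k\,y\,dv'\Big|\le\min\Big\{\frac{C_\mu}{(j+1)^{2/3}},\ \frac{C_{\mu,j}}{\ell}\Big\}.$$
The supremum over $j$ tends to zero as $\ell\to\infty$. Flatness is preserved, so $\mathcal T\mathcal K\subset\mathcal K$ for $q$ large.

**Existence.** The function $z=y-\beta b$ vanishes at $x=0$ and solves
$$(\partial_x-i\ell k)z=i\ell k\beta b+\frac{w\kappa\lambda Bb}{r\sqrt k},$$
which contains no derivatives of $X$. For fixed $q$, on any bounded range of $v$, it follows that
$$\sup_x|\mathcal TX-\mathcal TX'|\le C_q\int_0^v\sup_x|X-X'|\,dv' .$$
The Picard iterates thus converge locally uniformly to a fixed point in $\mathcal K$.

The smooth solution of the full characteristic problem also satisfies (20)–(23). By the same inequality, it equals the fixed point on every rectangle where it exists. Hence $r$ and $\Omega^2=4\kappa\lambda$ are locally bounded above and away from zero, and the extension principle gives existence on the whole strip.

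**Backscatter.** Let $\mathcal B_j$ be the class of functions for which each derivative $\partial_x^n\partial_v^{j'}$ with $j'\le j$ is bounded uniformly in $x,v,p,q$. We know that $X\in\mathcal B_0$.

Suppose that $X\in\mathcal B_j$. Then $\lambda$, $k$ and $\langle v\rangle^2f$ belong to $\mathcal B_j$. With $\tilde y=\langle v\rangle^2y$ we have
$$(\partial_x-i\ell k)\,\partial_v^{j'}\tilde y=\partial_v^{j'}\big(\langle v\rangle^2f\big)+i\sum_{n=1}^{j'}\binom{j'}n(\partial_v^nk)\,\ell\,\partial_v^{j'-n}\tilde y .$$
Proceed by induction on $j'\le j$. The right side is flat and lies in $\mathcal B_0$. The finite-order version of Lemma 1 gives $\partial_v^{j'}\tilde y\in\mathcal B_0$, and the equation itself then gives $\ell\,\partial_v^{j'}\tilde y\in\mathcal B_0$. Equations (22) and (23) now yield $X\in\mathcal B_{j+1}$. Thus $X$ and $\tilde y$ belong to $\mathcal B=\bigcap_j\mathcal B_j$.

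Finally restrict to $x\ge1/2$, where $b_0=0$. Suppose that $b,\tilde y\in\ell^{-n}\mathcal B$ there. Since $f$ is linear in $b$, equation (24) gives $\tilde y\in\ell^{-n-1}\mathcal B$. The same follows for $b=\int_0^v\sqrt k\,y\,dv'$. Induction on $n$ proves (19).

### B. The central region

Because of the backscatter, the $v$-derivatives of $\varphi$ need not vanish at $S$. We therefore cannot simply attach flat space there, and we fill in the center on a spacelike slice instead.

Follow the direction $\nabla r$ outwards from $S$. For $1\le r\le1+c$, with $c>0$ independent of $q$, this curve stays in $x\ge1/2$. On such a polar slice take the gauge $A_r=0$, and let $\Pi=(1-2m/r)^{-1/2}n^\mu D_\mu\varphi$, with $n^\mu$ the future unit normal. The Gauss and Hamiltonian constraints are
$$Q'=qr^2\,{\rm Im}(\varphi\Pi^*),\qquad 2m'=\Big(1-\frac{2m}r\Big)r^2\big(|\varphi'|^2+|\Pi|^2\big)+\frac{Q^2}{r^2}.\tag{25}$$
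The momentum constraint determines the only nonzero component $K^r{}_r$ of the extrinsic curvature algebraically.

By (19), $\varphi/p$ and $\Pi/p$ are $O(q^{-\infty})$ in every $C^n$ norm on $[1,1+c]$. They are smooth in $p$, because $\varphi$ is smooth in $p$ and vanishes at $p=0$. Extend them inwards, with support in $r\ge3/4$, by Seeley's extension operator [18], which is linear and bounded in every $C^n$ norm.

Take a real smooth function $\chi$ supported in $(\frac14,\frac12)$, with $\int r^2\chi'^2dr=2$. Add $pq^{-2}\alpha\chi$ to $\varphi$ and $ip\gamma\chi$ to $\Pi$, where $\alpha\in[\frac12,2]$, and integrate (25) from the center. This gives
$$Q(1)=qp^2\Big(I-q^{-2}\alpha\gamma\int r^2\chi^2dr\Big),$$
where $I=O(q^{-\infty})$ comes from the extension. We choose $\gamma=O(q^{-\infty})$ so that the bracket vanishes. Then
$$q^4m(1)/p^2=\alpha^2+O(q^{-4})$$
in $C^1$ as a function of $\alpha$. There is therefore a unique $\alpha$, smooth in $p$, for which (8) holds. By uniqueness for (25), we have smooth data on the ball $r\le1+c$ that agree with the beam solution for $r\ge1$.

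In the variables $(g,q\varphi,qA)$, the field equations contain $q$ only through a factor $q^{-2}$ multiplying the stress-energy tensor. In these variables our data converge smoothly to flat data as $q\to\infty$. By Cauchy stability, their development converges smoothly to flat space on a neighborhood of the closed domain of dependence $\mathcal D$ of the ball $r\le1$. By uniqueness, it agrees with the beam solution near $S$ in the wedge $u\le w$, $v\ge0$.

The past boundary of $\mathcal D$ continues the cone $u=w$ to the center. The convergence just proved, together with (19), shows that the data on this complete cone satisfy $qd\to0$. Lemma 2 gives a global smooth solution in $u\ge w$. It agrees with the development of the ball near $S$, so it joins the beam smoothly.

### C. The bounce

We now evolve to the past from the cones $v=0$ and $u=w$. Introduce null coordinates $U,V$ that increase to the past, with $r=1+V$ on $v=0$ and $r=1-U$ on $u=w$. In this subsection only, $\lambda=\partial_Vr$, $\nu=\partial_Ur$ and $\kappa=\Omega^2/4\lambda$. Equations (1)–(5) keep their form. Constants $C$ depend only on $R$.

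We claim that the solution exists on $0\le U\le\delta$, $0\le V\le R$, and that
$$0\le 2m/r\le\eta\qquad\text{wherever } U\ge\delta/2\ \text{ or }\ V\ge R-1 .\tag{26}$$

Define the flux
$$F(U,V)=\int_0^V\frac{r|D_V\varphi|^2}{\lambda}\,dV'=\ln\frac{\kappa(U,V)}{\kappa(U,0)} .$$
On $U=0$ we have $F\le Ck_0$, because $f_0=O(k_0)$. For $q$ large, $|\varphi|^2\le k_0$ on both initial cones. On $V=0$ we also have $Q^2\le k_0$, $0\le m\le k_0$ and $\kappa=(1-2m/r)^{-1}$.

Since $4\kappa=r\Omega^2/(r\lambda)$, equations (1) and (2) give
$$\partial_U\partial_VF=\frac\kappa r\,\partial_VF-\frac{3\kappa\lambda Q^2}{r^4}-\partial_V\frac{\kappa Q^2}{r^3}-2\,{\rm Re}\big[D_U\varphi\,(D_V\varphi)^*\big].$$
The wave equation gives
$$2\,{\rm Re}\big[D_U\varphi\,(D_V\varphi)^*\big]=\Big(\partial_U\partial_V+\frac\lambda r\partial_U+\frac\nu r\partial_V\Big)|\varphi|^2 .$$
Combining them, we obtain an identity in which $q$ does not appear:
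$$\partial_U\partial_V\big(F+|\varphi|^2\big)+\partial_U\frac{\lambda|\varphi|^2}{r}+\partial_V\frac{\kappa Q^2}{r^3}+\frac{3\kappa\lambda Q^2}{r^4}=\frac\kappa r\partial_VF+|\varphi|^2\partial_U\frac\lambda r-\frac\nu r\partial_V|\varphi|^2 .\tag{27}$$

On a subrectangle with one corner at the origin, put
$$\mathcal E=\sup\Big(F+|\varphi|^2+\int_0^UQ^2dU'\Big),$$
and assume that $\mathcal E\le\delta$. Then $1/2\le\kappa\le2$. As long as $\lambda>0$ we have $r\ge1/2$, and (1) gives $r\lambda=(1+V)e^{O(\delta)}$. Thus $\lambda$ and $r/(1+V)$ stay close to $1$, and $\Omega^2$ is bounded.

Integrating (1) in $V$ gives $|\nu|\le C(1+\int Q^2dV)$. Consequently
$$\int\sup_V|\nu|\,dU\le C\delta,\qquad \sup_V\int\Big|\partial_U\frac\lambda r\Big|\,dU\le C\delta .$$
The Cauchy–Schwarz inequality gives $\int\big|\partial_V|\varphi|^2\big|\,dV\le C\mathcal E$.

Now integrate (27) over $[0,U]\times[0,V]$. On the left, the contributions of the initial cones are $O(k_0)$, and all other terms are nonnegative. On the right, each term contributes at most $C\delta\mathcal E$. Hence
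$$\mathcal E\le Ck_0+C\delta\,\mathcal E .$$
Choosing first $\delta$ and then $k_0$ small, we get $\mathcal E\le Ck_0\le\delta/2$. Continuity and the extension principle give existence on the full rectangle.

The first equation in (5) shows that $m\ge0$ and that $m\le Ck_0+C\int_0^RQ^2dV$. Since $\iint Q^2dU\,dV\le Ck_0$, there is a cone $U=U_*\le\delta/2$ on which $m\le Ck_0/\delta$. We take $k_0$ so small that this bound is at most $\eta/4$. Then $2m/r<1$ on that cone, and so $\nu<0$.

By (3), the sign $\nu<0$ persists as $U$ increases. By (5), $m$ is then non-increasing in $U$. This proves (26) for $U\ge\delta/2$. For $V\ge R-1$ we have $\nu<0$ already on $U=0$. There the same argument gives $m\le M_p\le33$, while $r\ge R/2$. This completes the proof of (26).

Near $S$ this solution agrees with the development of the ball in Section V B. It therefore joins the other regions smoothly across $u=w$ and $v=0$. The exterior and the beam also join smoothly, because the data on $v=0$ are smooth at $u=0$.

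### D. The Cauchy data

In the bounce region take a smooth curve $U(V)$ with $U'<0$ and
$$U(0)=3\delta/4,\qquad U(R-1)=\delta/2,\qquad U(R)=0 .$$
It is spacelike. Continue it to the center through the nearly flat region $\mathcal D$. Continue it outwards through the RN region $r\ge1+R$, so that it becomes a static slice at large $r$. The constructed solutions depend smoothly on $p$ on compact sets, and spacelike graphs form a convex set, so these continuations can be chosen smoothly in $p$.

We obtain a hypersurface $\Sigma\simeq\mathbb R^3$ with induced data $\Psi_p$. The bound $0\le2m/r\le\eta$ follows from Lemma 2 in the interior, from (26) in the bounce region, and from the choice of $R$ in the exterior. For $p=0$, the scalar field, the charge and the mass vanish. This proves part 1.

### E. Nature of the final state

We return to the original meaning of $\lambda$, $\nu$ and $\kappa$. Let $H(r)=1-2M_p/r+Q_p^2/r^2$. The Eddington–Finkelstein advanced time of the exterior, evaluated along $u=0$, is
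$$\bar v=2\int_{1+w}^{1+w+v}\frac{dr}{H(r)} .\tag{28}$$
Let $v_\infty$ be the value of $v$ at which $\bar v$ diverges, which is also the supremum of $v$ on $\Sigma$.

For $p<p_*$ we have $H>0$, so $v_\infty=\infty$. For $p\ge p_*$ we have $H(1+w)>0$ and $1+w<M_p$. The beam then starts below the inner horizon radius $r_-$, and $v_\infty=r_--1-w$.

The part of our solution with $v<v_\infty$ to the future of $\Sigma$ fills the whole region of the $(u,v)$ plane determined by $\Sigma$ and the axis. It is therefore the maximal future development of $\Psi_p$.

**Collapse.** Let $p\ge p_*$. The development contains the RN exterior $r\ge r_+$ for $\bar v\ge0$, to the future of $\Sigma$. Null infinity is thus complete. On all outgoing cones later than the one containing $r=r_+$, the radius is bounded for $v<v_\infty$, so that cone is the event horizon. By (10), the black hole is extremal for $p=p_*$ and sub-extremal for $p>p_*$.

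For $p>p_*$ the RN spheres with $r_-<r<r_+$ are trapped. For $p=p_*$ we have $\lambda\ge0$ in the RN region, and $\lambda>0$ in the beam and the interior. In the bounce region, $\lambda/\Omega^2$ is non-increasing in $v$ by (3) and nonnegative at $v=0$. No sphere is trapped.

**Dispersion.** Let $p<p_*$. Every outgoing ray reaches $r=\infty$, so there is no black hole. The scalar field vanishes in the exterior and is $O(1/r)$ in the beam, and (17) and (18) hold in the interior. In particular the Bondi mass tends to zero.

Consider a future-inextendible causal geodesic with affine parameter $\tau$, angular momentum $J$ and squared norm $-\sigma\le0$. Both $u$ and $v$ are non-decreasing along it. At least one is unbounded, since the geodesic leaves every compact set.

If $u$ is bounded, then $v\to\infty$ and $r\to\infty$. The geodesic equation, with (3) and (4), gives
$$\ddot r=-r|D_u\varphi|^2\dot u^2-r|D_v\varphi|^2\dot v^2+\frac B2\Big(\sigma+\frac{J^2}{r^2}\Big)+\Big(1-\frac{2m}r\Big)\frac{J^2}{r^3}.$$
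Since $m$ and $Q$ are bounded, $\ddot r\le C$ for $r\ge1$. Thus $r$ cannot diverge at finite $\tau$.

If $u$ is unbounded, the geodesic eventually lies in the interior. In the coordinates of Section IV C the metric is $4\kappa\nu\,du^2-4\kappa\,du\,dr+r^2d\omega^2$, and $P=\kappa\dot u\ge0$ satisfies
$$\dot P=-\nu_rP\dot u+\frac{\kappa_r}{4\kappa}\Big(\sigma+\frac{J^2}{r^2}\Big)-\frac{J^2}{2r^3}\ \le\ \frac{CP\dot u}{T^2}+C .$$
Here (18) makes the sum of the terms in $J$ nonpositive. When a radial geodesic crosses the axis, $P$ can only jump downwards. As $\int T^{-2}du<\infty$, Gronwall's inequality gives $P\le C(1+\tau)$. Thus $u$ cannot diverge at finite $\tau$ either, and the geodesic is complete.

**Prescribing the mass.** The construction works for all $q$ above some $q_0(\eta)$. By (9) and (10), the critical mass $M_{p_*}=2p_*^2$ is continuous in $q$ and close to $2$. Hence $qM_{p_*}$ takes every sufficiently large value. The equations are invariant when lengths are multiplied by a constant and $q$ is divided by it. This gives any prescribed pair $(q,M)$ with $qM\ge N$, and completes the proof of the theorem. ∎

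### F. Behavior near the threshold

The transversal crossing in (10) gives $M_p^2-Q_p^2=a(p-p_*)+O((p-p_*)^2)$ with $a>0$. On the collapsing side, the surface gravity is therefore
$$\frac{\sqrt{M_p^2-Q_p^2}}{r_+^2}\sim\frac{\sqrt{a(p-p_*)}}{M^2}.$$
On the dispersing side, (28) shows that the front of the beam reaches any fixed radius larger than $M$ at advanced time
$$\bar v=\frac{2\pi M^2}{\sqrt{a(p_*-p)}}+O(1).$$
These laws may be compared with the scaling laws in [10, 11].

## VI. Conclusions

We have shown that an extremal RN black hole lies on the boundary between dispersion and collapse for the Einstein–Maxwell–Klein–Gordon system with a regular center. Along our families the final mass jumps from zero to $M$ at the threshold. An arbitrarily small smooth change in the critical data replaces the black hole by a future complete, dispersing spacetime.

Every member of the family with $Q>M$ disperses completely, and no naked singularity appears as the threshold is crossed. This agrees with the support for cosmic censorship found in [3], even though the final ratio $Q/M$ reaches $1$. The critical member is also a $C^\infty$ example of collapse to an exactly extremal black hole, where the gluing constructions [5, 8] give finite differentiability.

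The theorem has several limitations. It requires $|q|M$ to be large, and we do not know whether it holds down to Lee's value $1/2$. Our data are not time symmetric, and we make no claim about past completeness or about the stability of the threshold under general perturbations. Finally, although $2m/r$ is arbitrarily small on $\Sigma$, for $p\ge p_*$ the central part of $\Sigma$ lies behind the event horizon, unlike in [5]. Moving $\Sigma$ entirely outside the black hole would require following the radiation of Section V C backwards through the center.

## References

[1] M. W. Choptuik, Phys. Rev. Lett. **70**, 9 (1993).

[2] C. Gundlach and J. M. Martín-García, Phys. Rev. D **54**, 7353 (1996); S. Hod and T. Piran, Phys. Rev. D **55**, 3485 (1997).

[3] J. M. Torres and M. Alcubierre, *Gravitational collapse of charged scalar fields*, arXiv:1407.7885.

[4] T. Mädler, R. Gannouji, S. L. Liebling and E. Gallo, *Near-extremal black-hole formation observed from null infinity*, arXiv:2610.23486.

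[5] C. Kehle and R. Unger, *Gravitational collapse to extremal black holes and the third law of black hole thermodynamics*, arXiv:2211.15742.

[6] M. Gadioux, H. S. Reall and J. E. Santos, *Formation of extremal Reissner–Nordström black holes: insights from numerics*, arXiv:2512.10008.

[7] B. Schneider, *Scalar charge bounds for extremal black hole formation*, arXiv:2608.23355.

[8] J. Lee, *A sharp threshold for extremal characteristic gluing*, arXiv:2612.41294.

[9] C. Kehle and R. Unger, *Extremal black hole formation as a critical phenomenon*, arXiv:2402.10190.

[10] Y. Angelopoulos, C. Kehle and R. Unger, *The moduli space of dynamical spherically symmetric black hole spacetimes and the extremal threshold*, arXiv:2603.10378.

[11] Z. Gelles and F. Pretorius, *A nonlinear endpoint of charged horizon instabilities*, arXiv:2602.11256.

[12] S. Mittal, C. Gundlach and L. Martel, *Critical and extremal gravitational collapse of a spherical charged scalar field in 4+1 spacetime dimensions*, arXiv:2609.17207.

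[13] A. Ori, Class. Quantum Grav. **8**, 1559 (1991).

[14] J. Kommemi, *The global structure of spherically symmetric charged scalar field spacetimes*, Commun. Math. Phys. **323**, 35 (2013), arXiv:1107.0949.

[15] D. Christodoulou, Commun. Math. Phys. **105**, 337 (1986).

[16] D. Chae, Ann. Henri Poincaré **4**, 35 (2003).

[17] L. Rodino, *Linear Partial Differential Operators in Gevrey Spaces* (World Scientific, 1993).

[18] R. T. Seeley, Proc. Amer. Math. Soc. **15**, 625 (1964).
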